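\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbf C}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\bM}{\overline{\mathcal M}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\HH}{\mathbb H}
\newcommand{\tN}{\widetilde N}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\mult}{mult}

\title[Hurwitz numbers and pinched curves]{Hurwitz numbers with arbitrary
ramification\\ and the Hodge bundle of pinched curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We extend the Ekedahl--Lando--Shapiro--Vainshtein formula from coverings of
$\CP^1$ with one degenerate branch point to coverings of any genus with any
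number of arbitrary branch points. The formula keeps its shape. The Hodge
bundle is replaced by the Hodge bundle of the curve obtained by pinching the
prescribed ramification over each finite branch point. We extend this bundle
to a toroidal space that does not depend on the orders of the poles.
\end{abstract}
\maketitle

\section{Introduction and main results}

Let $f\colon C\to\CP^1$ be a meromorphic function on a compact connected
complex curve of genus $g$, with poles of orders $k_1,\dots,k_n$ and degree
$k=k_1+\dots+k_n$. Fix distinct finite points $a_1,\dots,a_s$ and a collection
$\nu=(\nu^1,\dots,\nu^s)$ of nonempty partitions with all parts at least $2$.
We require that the multiple roots of $f-a_j$ have multiplicities $\nu^j$, and
that all other finite critical values be nondegenerate. List the parts of all
the $\nu^j$ as $e_1,\dots,e_m$, where $e_l$ belongs to $\nu^{j(l)}$, and put
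$b=\sum(e_l-1)$. There are then
$$r=k+n+2g-2-b$$
further critical values. Once they are fixed, there are finitely many such
coverings up to isomorphism. Their number, each counted with weight
$1/\#\Aut f$, is the \emph{Hurwitz number} $h_{g;k_1,\dots,k_n;\nu}$. Every
Hurwitz number of the sphere has this form, and the problem of finding them
goes back to~\cite{Hu}.

For $s=0$, Ekedahl, Lando, Shapiro and Vainshtein \cite{ELSV1,ELSV2} wrote
this number as one Hodge integral; see also~\cite{GV}. For $s=1$, the case of
double Hurwitz numbers, there are formulas involving roots of line bundles
\cite{JPT,DL,BDKLM} or logarithmic double ramification cycles~\cite{CMR}. For
general $s$, Hurwitz numbers and Hurwitz cycles are tied to Hodge integrals by
triangular systems of relations that mix different genera and profiles
\cite{OP,FaP,NS}; see~\cite{Be} for strata of exact differentials. Kazaryan and
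Lando~\cite{KL} approached the general case through the strata of the
completed Hurwitz space, and the case $g=0$, $s=1$ is treated in~\cite{KLZ}.
The obstacle on that route is the contribution of functions that are constant
on components of the curve. We remove this contribution and obtain a single
integral for all $g$, $s$ and $\nu$.

Assume $2g-2+n+m>0$. Denote the points of $\bM_{g,n+m}$ by
$(C;p_1,\dots,p_n;q_1,\dots,q_m)$ and put
$$D_j=\sum_{j(l)=j}e_lq_l,\qquad D=D_1+\dots+D_s .$$
For smooth $C$, the \emph{pinched curve} $C'$ is obtained by collapsing each
subscheme $D_j$ to a point. Its functions are the functions on $C$ that are
constant on each $D_j$. The spaces $H^1(C',\cO_{C'})$ form a vector bundle of
rank $g+b+m-s$, the dual Hodge bundle of the pinched curves.

Let $N\to\bM_{g,n+m}$ be the total space of the sum of the tangent lines at
$p_1,\dots,p_n$. The torus $\mathbf T=(\C^*)^n$ scales the summands, with
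weights $w_1,\dots,w_n$. Theorem~\ref{bundle} below extends the bundle just
described to an equivariant vector bundle $\HH$ on a toroidal blow-up
$\rho\colon\tN\to N$. Using its equivariant total Chern class, put
$$\Omega_\nu(w_1,\dots,w_n)=\rho_*c(\HH)\in
A^*_{\mathbf T}(N)=A^*(\bM_{g,n+m})[w_1,\dots,w_n].$$
Chow groups have rational coefficients. None of $\tN$, $\HH$, $\Omega_\nu$
depends on the $k_i$. We write $\psi_i$ for the cotangent class at $p_i$.

\begin{theorem}\label{main}
If $r\ge0$, the Hurwitz number $h_{g;k_1,\dots,k_n;\nu}$ equals
\begin{equation}\label{elsv}
\frac{r!}{\#\Aut(k_1,\dots,k_n)\prod_j\#\Aut(\nu^j)}
\prod_{i=1}^n\frac{k_i^{k_i}}{k_i!}
\int_{\bM_{g,n+m}}
\frac{\Omega_\nu(1/k_1,\dots,1/k_n)}{(1-k_1\psi_1)\cdots(1-k_n\psi_n)} .
\end{equation}
\end{theorem}

For $s=0$ nothing is pinched, $\tN=N$ and
$\Omega_\nu=1-\lambda_1+\dots\pm\lambda_g$, so \eqref{elsv} is the formula
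of~\cite{ELSV1,ELSV2}. From now on we assume $s\ge1$.

The polynomiality of the numbers with $s=0$ extends as follows.

\begin{theorem}\label{poly}
For fixed $g$, $n$ and $\nu$, the integral in \eqref{elsv} is a Laurent
polynomial in $k_1,\dots,k_n$. Its terms have total degrees between
$2g-3+n+s-b$ and $3g-3+n+m$. If $2g-2+n>0$, its part of top degree is
$k^m\int_{\bM_{g,n}}\prod_i(1-k_i\psi_i)^{-1}$.
\end{theorem}

When all critical points are marked, the integrand also gives the class of the
Hurwitz locus. Let $H\subset\mathcal M_{g,n+m}$ be the locus of smooth curves
carrying a function with polar divisor $P=\sum k_ip_i$ that is constant on
each $D_j$.

\begin{theorem}\label{locus}
If $r=0$ and $s\ge2$, then $H$ has pure dimension $s-2$ (or is empty), and
$$\prod_{i=1}^n\frac{k_i^{k_i}}{k_i!}\cdot
\frac{\Omega_\nu(1/k_1,\dots,1/k_n)}{\prod_i(1-k_i\psi_i)}
=[\,\overline H\,]+(\text{classes of dimension less than }s-2).$$
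\end{theorem}

All three theorems rest on the extension $\HH$, which we now describe. Pull
the universal curve back to $N$ and blow up the section $p_i$ over the divisor
where the $i$th vector vanishes. This identifies $N$ with the moduli stack of
nodal marked curves that have a nonzero tangent vector $\tau_i$ at each $p_i$
and finitely many automorphisms. Over that divisor, $p_i$ lies alone on a
rational tail. The singular curves form a normal crossings boundary in $N$,
whose cones parametrize dual graphs $G$ with edge lengths.

Call a vertex of $G$ a \emph{root} if its component carries some $p_i$. Let
$\kappa(v)$ be the degree of $\omega_C(-\sum(e_l-1)q_l)$ on the component
$C_v$. Consider the continuous functions $\alpha\ge0$ on the metric graph that
vanish at the roots and are concave and piecewise linear, with integer slopes,
on each edge. Among those that minimize
\begin{equation}\label{energy}
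F(\alpha)=\frac12\int_G(\alpha')^2+\sum_v\kappa(v)\alpha(v),
\end{equation}
let $\alpha$ be the one with the least values at the vertices. Let
$\delta_{ll'}$ be the maximum, over all paths from the vertex of $q_l$ to that
of $q_{l'}$, of the minimum of $\alpha$ on the path.

We shall see that $\alpha$ exists and becomes linear in the edge lengths on an
iterated blow-up $\rho\colon\tN\to N$ of boundary strata. Inserting a rational
component at each break point of $\alpha$ gives a family of nodal curves
$\pi\colon\cC\to\tN$. Then $\alpha$ defines a vertical effective Cartier
divisor $A$ on $\cC$, and $\delta_{ll'}$ defines a boundary divisor
$\Delta_{ll'}$ on $\tN$. Write $a(l)$ for $a_{j(l)}$ and put
$$\cL=\cO_{\cC}(-D-A),\qquad
V=\{a\in\cO_{\tN}^{\,s}:\ a_1=0,\ \ a(l)\equiv a(l')\bmod\Delta_{ll'}
\text{ for all }l,l'\}.$$

\begin{theorem}\label{bundle}
The sheaf $R^1\pi_*\cL$ is a vector bundle, and $V$ is naturally a subbundle
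of rank $s-1$. The quotient $\HH$ has fiber $H^1(C',\cO_{C'})$ at every smooth
curve. There are boundary divisors $\Delta_1,\dots,\Delta_{s-1}$, given in
Proposition~\ref{V}, such that
\begin{equation}\label{chern}
c(\HH)=\frac{c(-R\pi_*\cL)}{(1-\Delta_1)\cdots(1-\Delta_{s-1})}.
\end{equation}
The polynomial $\Omega_\nu$ does not depend on the choice of $\tN$, and its
coefficients are tautological classes.
\end{theorem}

The proof gives a finite procedure for computing $\Omega_\nu$ that involves no
Hurwitz numbers. The first example in Section~4 shows that the blow-up cannot
be avoided.

The use of principal parts and of the Lyashko--Looijenga map comes
from~\cite{ELSV1,ELSV2}, and that of the branch morphism and localization
from~\cite{FnP,GV}. The inequalities that characterize $\alpha$ are a variant
of the stability conditions for compactified Jacobians~\cite{Ca}, adapted to
the constraint $\alpha\ge0$. Subdividing the moduli space according to such
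conditions is the method of~\cite{AP,HMPPS}.

We treat only the sphere. Cutting a target of positive genus along circles
expresses its Hurwitz numbers through those of the sphere, hence through the
integrals~\eqref{elsv}, but we have not found a formula with a single bundle in
that case. For varying targets of positive genus, Theorem~\ref{locus} cannot
hold in general with a tautological integrand, by the examples of~\cite{GP}.

\section{Proof of Theorem~\ref{bundle}}

Fix the values of a function at the vertices of $G$, and let $\sigma$ be its
mean slope on an edge of length $\ell$. The contribution of this edge to
\eqref{energy} is least exactly when the function has slope
$\lceil\sigma\rceil$ followed by slope $\lfloor\sigma\rfloor$. It then equals
$\ell\phi(\sigma)$, where $\phi$ is the piecewise linear interpolation of
$\sigma^2/2$ at the integers. So we consider only nonnegative functions of
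this shape that vanish at the roots.

Let $G'$ be the subdivision of $G$ at the break points, and put $\kappa=0$ at
the new vertices. For a vertex $v$ of $G'$ put
$$E(v)=\kappa(v)-(\text{sum of the outgoing slopes at }v).$$
Thus $E=1$ at a break point. For a set $S$ of vertices of $G'$, let
$E(S)=\sum_{v\in S}E(v)$, and let $\partial S$ be the set of edges leaving $S$.

\begin{proposition}\label{alpha}
The least minimizer $\alpha$ exists. It is the only function of the above
shape such that
\begin{align}
2E(S)&\ge-\#\partial S &&\text{if $S$ contains no root},\label{low}\\
2E(S)&\le\#\partial S &&\text{if $\alpha>0$ on $S$},\label{up}
\end{align}
with strict inequality in \eqref{up} when $S$ contains a vertex of $G$. It is
compatible with isomorphisms and with contraction of edges. The cones of $N$
split into finitely many rational cones, on each of which $G'$ and the slopes
are constant and the edge lengths of $G'$ are integral linear functions.
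\end{proposition}

\begin{proof}
In terms of the vertex values, $F$ is convex, piecewise linear, and tends to
infinity at infinity. Let $S_0$ be a set of vertices of $G$. The right and left
derivatives of $F$ in the direction of the indicator function of $S_0$ are
$$F_+(S_0)=\kappa(S_0)-\sum\bigl(\lceil\sigma\rceil-\tfrac12\bigr),\qquad
F_-(S_0)=\kappa(S_0)-\sum\bigl(\lfloor\sigma\rfloor+\tfrac12\bigr),$$
where $\sigma$ runs over the mean slopes on the edges of $G$ leaving $S_0$.
Consider the sets $S$ obtained by adding break points to $S_0$. Edge by edge
one checks two facts. The minimum of $E(S)+\frac12\#\partial S$ is $F_+(S_0)$,
attained by adding none. The maximum of $E(S)-\frac12\#\partial S$ is
$F_-(S_0)$, attained by adding all those adjacent to $S_0$. By concavity,
$\alpha>0$ at these break points if $\alpha>0$ on $S_0$. So \eqref{low} says
that $F_+(S_0)\ge0$ if $S_0$ has no root, and \eqref{up} with its strictness
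clause says that $F_-(S_0)<0$ if $S_0\ne\emptyset$ and $\alpha>0$ on $S_0$.

Every minimizer satisfies the first condition, and a minimizer with the least
sum of vertex values satisfies both. Suppose that $\alpha$ satisfies the second
condition and $\beta$ the first, and that $\alpha-\beta$ has a positive maximum
over the vertices of $G$, attained on the set $S_0$. On every edge leaving
$S_0$ the mean slope of $\alpha$ is smaller than that of $\beta$. Hence
$0>F^\alpha_-(S_0)\ge F^\beta_+(S_0)\ge0$, which is absurd. So
$\alpha\le\beta$ at all vertices. This proves existence and uniqueness.

The slopes are bounded independently of the lengths. Indeed, for $c>0$ and
$S=\{\alpha>c\}$, inequality \eqref{up} says that the sum of
$|\text{slope}|-\frac12$ over $\partial S$ is at most $-\kappa(S)$. So there
are finitely many \emph{types}, a type consisting of $G'$, the slopes, and the
set of vertices where $\alpha=0$. Conditions \eqref{low} and \eqref{up} depend
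only on the type. The edge lengths of $G'$ that realize a given type form a
relatively open rational cone. By uniqueness it projects injectively to the
cone of $G$, so on the image these lengths are linear. A point of its closure
gives a function on a contraction of $G'$. That function again satisfies
\eqref{low} and \eqref{up}, since $E(S)$ and $\#\partial S$ do not change when
$S$ is replaced by its preimage. This proves compatibility with contraction.

Finally let the lengths of $G$ be integers, and suppose that the set $S_0$ of
vertices of $G$ where $\alpha$ is not an integer is nonempty. No mean slope
leaving $S_0$ is an integer, so $0\le F_+(S_0)=F_-(S_0)<0$, a contradiction.
Hence the vertex values are integers, and so are the positions
$(\sigma-\lfloor\sigma\rfloor)\ell$ of the break points.
\end{proof}

Choose an iterated blow-up $\rho\colon\tN\to N$ along smooth closures of
boundary strata, with simple normal crossings boundary, such that the type is
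constant in the interior of each cone and the linear functions $\alpha(v)$,
$v\in G'$, are totally ordered on it. Each $\delta_{ll'}$ then equals one of
the $\alpha(v)$ on each cone. The graphs $G'$ define the family
$\pi\colon\cC\to\tN$, and everything is $\mathbf T$-equivariant.

Near a point of $\tN$, a nonnegative integral linear function $\ell$ on its
cone defines a monomial $t^\ell$ in the equations of the boundary. A node of
length $\ell$ has equation $xx'=t^\ell$. The divisor $A$ has equation
$t^{\alpha(v)}$ at the points of $C_v$ that are not nodes. At a node it has
equation $t^{\alpha(v)}x^\sigma$, where $x$ is the coordinate on $C_v$ and
$\sigma$ is the outgoing slope. In particular $A$ misses the sections $p_i$.

\begin{proposition}\label{V}
The sheaf $V$ is locally free. Join $j(l)$ to $j(l')$ by an edge of weight
$\delta_{ll'}$ for all $l,l'$. Let $\Delta_1\le\dots\le\Delta_{s-1}$ be the
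divisors given on each cone by the weights of a maximal spanning tree on
$\{1,\dots,s\}$. Then $c(V)=\prod_j(1-\Delta_j)$. Moreover, there is a
homomorphism $V\to\pi_*\cO_{D+A}$, $a\mapsto\bar a$, such that $\bar a=a_j$ on
$D_j$.
\end{proposition}

\begin{proof}
The weight of an edge outside the tree is at most each weight on the tree path
between its ends. So the congruences of the tree imply all the others, and the
quotients
\begin{equation}\label{coord}
\bigl(a(l')-a(l)\bigr)/t^{\delta_{ll'}}
\end{equation}
for the edges of the tree are local coordinates on $V$. The boundary divisors
define a smooth map from $\tN$ to the quotient of a smooth toric variety by its
torus, and $V$ is the pullback of the toric bundle given by the same
congruences. Equivariant Chern classes on a smooth toric variety are determined
on the affine charts. This gives $c(V)$.

For a vertex $v$ of $G'$, let $S_v$ be the connected component of $v$ in the
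subgraph where $\alpha\ge\alpha(v)$. We claim that $S_v$ carries some $q_l$.
This is clear if $\alpha(v)=0$. Otherwise $S_v$ has no root, and every edge
leaving it has negative slope. Let $g'$ be the arithmetic genus of its
subcurve. If it carried no $q_l$, then $E(S_v)\ge2g'-2+2\#\partial S_v$, and
\eqref{up} would force $g'=0$ and $\#\partial S_v=1$. Our curves have no
unmarked rational tails, so the claim follows.

For a point $y$ of a fiber, let $v(y)$ be its component, taking the one with
the larger $\alpha$ at a node. Say that $q_l$ \emph{controls} $y$ if $q_l$ lies
on $S_{v(y)}$, except that a marked point $q_l$ is controlled only by itself.
A point that controls $y$ also controls all nearby points of $\cC$, because the
inequalities between the $\alpha(v)$ hold on the whole closed cone. If two
different points $q_l$, $q_{l'}$ control $y$, then
$\delta_{ll'}\ge\alpha(v(y))$. So $a(l)-a(l')$ is divisible by
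$t^{\alpha(v(y))}$, which lies in $\cL$ near $y$. Hence the functions $a(l)$,
for $q_l$ a controlling point, glue to a function $\bar a$ on $D+A$.
\end{proof}

Composing with the coboundary we get a map $V\to R^1\pi_*\cL$. To study it on
fibers, let $\cK\subset\cO_\cC(P)\oplus\pi^*V$ be the sheaf of pairs $(f,a)$
with $f=\bar a$ on $D+A$. It is an extension of $\pi^*V$ by $\cL(P)$, so it is
locally free. There is an exact sequence of sheaves flat over $\tN$,
\begin{equation}\label{seq}
0\to\cL\to\cK\to\bigl(\cO_\cC(P)/\cO_\cC\bigr)\oplus\pi^*V\to0 .
\end{equation}

A \emph{twisted function} on a fiber $C$ is a section of $\cK|_C$. It has an
underlying section $f$ of $\cO_C(P)$ and a vector $a$ in the fiber of $V$,
which we extend to a local section of $V$. Near a point controlled by $q_l$,
the twisted function is the restriction of a pair $(a(l)+\varphi,a)$ with
$\varphi$ a local section of $\cL(P)$. The relative differential maps $\cL(P)$
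to
$$\cW=\omega_\pi\Bigl(\sum p_i+\sum q_l\Bigr)\otimes\cL(P).$$
It is linear over the base and kills the $a(l)$. So the forms $d\varphi$ glue
to a section $\eta$ of $\cW|_C$. The degree of $\cW$ on a component $C_v$ that
is not a root is $E(v)$.

\begin{proposition}\label{inj}
A twisted function with zero principal parts is zero.
\end{proposition}

\begin{proof}
The function $f$ is constant, so $\eta$ vanishes on the components where
$\alpha=0$. Let $S$ be the set of components on which $\eta$ is not identically
zero. Then $\alpha>0$ on $S$, and $\eta$ vanishes at the nodes $\partial S$, so
$E(S)\ge\#\partial S$. By \eqref{up}, $S$ is empty. Thus $\eta=0$.

Take a vertex $v$ and a point $q_l$ on $S_v$. Remove the nodes $\partial S_v$
from the subcurve of $S_v$; what remains is connected. Each of its points is
controlled by some $q_{l'}$ on $S_v$, and near it both $\varphi$ and
$a(l')-a(l)$ are divisible by $t^{\alpha(v)}$. So the expressions
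$$\bigl(\varphi+a(l')-a(l)\bigr)/t^{\alpha(v)}$$
restrict to a regular function $\chi$ on this punctured subcurve. Since
$\eta=0$, we have $d\chi=0$. Since $\chi(q_l)=0$, we get $\chi=0$.

Given $l$ and $l'$, apply this to a lowest vertex $v$ of a path that realizes
$\delta_{ll'}$. Then $\chi(q_{l'})$ is the value of \eqref{coord}. So $a=0$ in
the fiber of $V$, and the twisted function is a section of $\cL|_C$. At the
general point of any $C_v$ this section is $t^{\alpha(v)}\chi$ for the function
$\chi$ attached to $v$, so it is zero.
\end{proof}

By \eqref{seq}, on every fiber $H^0(C,\cL|_C)=0$ and the fiber of $V$ injects
into $H^1(C,\cL|_C)$. So $R^1\pi_*\cL$ is a vector bundle, $V$ is a subbundle,
and \eqref{chern} follows from Proposition~\ref{V}. For smooth $C$, the
sequence $0\to\cO_C(-D)\to\cO_{C'}\to\C^s\to0$ identifies the fiber of $\HH$
with $H^1(C',\cO_{C'})$. Both $R^1\pi_*\cL$ and, by \eqref{coord}, $V$ commute
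with pullback to a further blow-up. Hence $\Omega_\nu$ does not depend on
$\tN$. The next statement completes the proof of Theorem~\ref{bundle}.

\begin{proposition}
The coefficients of $\Omega_\nu$ are tautological.
\end{proposition}

\begin{proof}
We use two known facts. First, on a smooth space with normal crossings
boundary, the strata decorated with Chern roots of their normal bundles span a
ring, and these rings are preserved by pushforward along blow-ups of strata
\cite[\S5]{MPS}. The equivariant version follows by passing to the Borel
construction. Second, on the stack of prestable curves and its iterated
universal curves, the strata decorated with $\psi$ and $\kappa$ classes span
rings that are preserved by pushforward and pullback along forgetful and gluing
maps~\cite{BS}.

The quotient $[N/\mathbf T]$ is open in the stack of prestable curves. Let
$N_0=N$, and let $N_{u+1}\to N_u$ be the universal curve, regarded as a space
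of curves with one more marked point. Put $N'_0=\tN$. Choose inductively
iterated blow-ups of strata $N'_{u+1}\to N_{u+1}$, with simple normal crossings
boundary, that map birationally onto $\cC\times_{\tN}N'_u$. The latter space
has toric, hence rational, singularities. So the pullback of $R\pi_*\cL$ to
$N'_u$ is the derived pushforward from $N'_{u+1}$ of the line bundle of a
divisor supported on the boundary.

The relative logarithmic cotangent bundle of $N'_{u+1}\to N'_u$ is the
cotangent line at the last point. By Grothendieck--Riemann--Roch, each
component of the Chern character of that pullback is therefore the pushforward
of a polynomial in boundary divisors and the last $\psi$ class.

By \eqref{chern}, $c(\HH)$ is a polynomial in boundary divisors and components
of $\operatorname{ch}(R\pi_*\cL)$. Take a monomial with $u$ factors of the
second kind. Applying the projection formula $u$ times, we write it as the
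pushforward from $N'_u$ of a polynomial in boundary divisors and $\psi$ classes
pulled back from $N_1,\dots,N_u$. Push it forward to $N_u$ by the first fact,
and then to $N$ by the second. The result is a combination of decorated strata.
The zero section of $N$ is the stratum with $n$ rational tails, so the
restriction to it is a polynomial in the $w_i$ with tautological coefficients.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Let $\cP\to N$ be the affine bundle of principal parts
$$z_i^{-k_i}+c_{i,k_i-1}z_i^{1-k_i}+\dots+c_{i,1}z_i^{-1},\qquad i=1,\dots,n,$$
where $z_i$ is a coordinate at $p_i$ with $dz_i(\tau_i)=1$. Let
$\widetilde\cP$ be its pullback to $\tN$. The coboundary of \eqref{seq} is a
section $\mu$ of $R^1\pi_*\cL$ over $\widetilde\cP\times_{\tN}V$. Its zero
locus $Z$ parametrizes the twisted functions with leading terms $z_i^{-k_i}$.

Since $V$ is a subbundle, $Z$ is also the zero locus in $\widetilde\cP$ of a
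section of $\HH$. So it carries a localized top Chern class
$[Z]^{\mathrm{vir}}$, of dimension
$$(3g-3+n+m+k)-(g+b+m-s)=r+s-1 .$$

At a point of $Z$, the underlying map $f\colon C\to\CP^1$ is nonconstant
exactly on the roots, and $f(q_l)=a(l)$. Such maps have a branch divisor of
degree $2g-2+2k$ that varies algebraically in families~\cite{FnP}. A connected
component $B$ of a fiber of $f$, of local degree $d_B$, contributes to it as
follows. A smooth point contributes $d_B-1$, and a node contributes $d_B$. A
curve of arithmetic genus $g_B$ meeting the rest of $C$ in $\beta_B$ points
contributes
\begin{equation}\label{ghost}
d_B+2g_B-2+\beta_B .
\end{equation}
The finite part of the branch divisor has degree $r+b$. We identify effective
divisors of degree $d$ on $\C$ with points of the space $\Pol_d$ of monic
polynomials.

\begin{proposition}\label{branch}
At every point of $Z$, the finite part of the branch divisor equals
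$$\sum_l(e_l-1)[a(l)]+\sum_\Xi m_\Xi\,[f(\Xi)],$$
where $\Xi$ runs over the connected components of the zero set of $\eta$ and
all $m_\Xi$ are positive.
\end{proposition}

\begin{proof}
Let $B$ be a point or a connected subcurve of $C$. Consider a section of a line
bundle that does not vanish identically on any component meeting $B$ and not
contained in it. Define $\mult_B$ of the section as the degree of the bundle on
$B$ plus the orders of the section on the branches of those components at $B$.

Now let $B$ be a connected component of a finite fiber of $f$. By the formulas
above, its contribution to the branch divisor is $\mult_B df$, with $df$
regarded as a section of $\omega_C$. Near $B$, the form $df$ is the product of
$\eta$ and the equation of $A+\sum(e_l-1)q_l$. The equation of $A$ has
$\mult_B=0$. Indeed, the degree of $A$ on $B$ is the sum of the slopes leaving
$B$, and its orders on the adjacent roots are the opposite numbers. Hence
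$$\mult_B df=\sum_{q_l\in B}(e_l-1)+\mult_B\eta .$$

The form $\eta$ does not vanish at the $p_i$, and it does not vanish identically
on a root. So each $\Xi$ lies in some $B$, and $\mult_B\eta$ is the sum of the
numbers $m_\Xi=\mult_\Xi\eta$ over $\Xi\subset B$. If $\Xi$ is a point, then
$m_\Xi>0$. If it is a curve with vertex set $S$, then \eqref{low} gives
$m_\Xi\ge E(S)+\#\partial S\ge\frac12\#\partial S>0$.
\end{proof}

We can therefore define, on $Z$ with its reduced structure, the
\emph{Lyashko--Looijenga map}
$$LL=\Bigl(a_2,\dots,a_s,\ \sum m_\Xi[f(\Xi)]\Bigr)\colon\
Z\to\C^{s-1}\times\Pol_r .$$
It is a morphism, because multiplication by $\prod_l(x-a(l))^{e_l-1}$ is a
closed embedding of its target into $\C^{s-1}\times\Pol_{r+b}$.

\begin{proposition}\label{proper}
The map $LL$ is proper.
\end{proposition}

\begin{proof}
Take a family in $Z$ over a punctured disc whose image under $LL$ has a limit.
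After contracting the inserted components, the maps $f$ form a family of stable
maps. Take its stable limit, after a base change if necessary. In the limit no
$q_l$ lies over $\infty$, and the branch divisor has multiplicity $k-n$ at
$\infty$.

Let $B$ be a connected component of the fiber over $\infty$, containing $n_B$
of the points $p_i$. Then $d_B=\sum_{p_i\in B}k_i$, so $n_B\ge1$. If $B$ is a
point, it contributes $d_B-n_B$. If $B$ is a curve, it contributes more than
$d_B-n_B$, by \eqref{ghost} and stability. Since $\sum(d_B-n_B)=k-n$, every $B$
is a point.

So the limit has polar divisor $P$. The vectors $\tau_i$, which are roots of
the leading coefficients, have nonzero limits, and the family has a limit in
$\cP$. Since $\rho$ is proper and $Z$ is closed in the separated stack
$\widetilde\cP$, the family has a unique limit in $Z$.
\end{proof}

\begin{proposition}\label{trans}
Let $z\in Z$ be a point at which $\eta$ vanishes identically on no component.
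Then $\mu$ is transverse to zero at $z$, even after restriction to the boundary
stratum through $z$. In particular, near $z$ the locus $Z$ is smooth of
dimension $r+s-1$, and the smooth curves are dense in it.
\end{proposition}

\begin{proof}
Put $\cL'=\cL(P-\sum p_i)$. The derivatives of $\mu$ with respect to the
coefficients of the principal parts span the kernel of
$H^1(C,\cL|_C)\to H^1(C,\cL'|_C)$. It remains to show that the other
derivatives along the stratum span $H^1(C,\cL'|_C)$.

Let $\Theta=\omega_C^{-1}(-2\sum p_i-\sum q_l)$. The Kodaira--Spencer map $KS$
from the logarithmic tangent space of $\tN$ to $H^1(C,\Theta)$ is an
isomorphism. This is standard for $N$, and toroidal modifications of the base
and of the curve change neither side.

Let $\xi$ be a local logarithmic vector field on $\tN$. It preserves monomial
ideals. So by \eqref{coord} it lifts to a logarithmic vector field on
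$\widetilde\cP\times_{\tN}V$ that kills $a_1,\dots,a_s$. This lift is tangent
to the boundary strata. Cover the family of curves near $z$ by small open sets
$U_\beta$, each controlled by one point $q_{l_\beta}$. On $U_\beta$ choose a
further logarithmic lift $\xi_\beta$ that preserves the marked points and the
$\tau_i$. Choose also a function $f_\beta\in a(l_\beta)+\cL(P)$ that has the
tautological principal parts and represents the given twisted function
over $z$.

Up to sign, $\mu$ is the class of the cocycle $f_\beta-f_\gamma\in\cL$, which
vanishes in $\cL|_C$. Its derivative at $z$ is therefore the restriction to $C$
of
$$\xi_\beta(f_\beta-f_\gamma)=
(\xi_\beta f_\beta-\xi_\gamma f_\gamma)-(\xi_\beta-\xi_\gamma)f_\gamma .$$
Here $\xi_\beta f_\beta\in\cL'$, because $\xi_\beta$ kills $a(l_\beta)$,
preserves $\cL(P)$, and the leading coefficients are constant. So the first
term on the right is a coboundary in $\cL'$, and the derivative has class
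$\pm\eta\cdot KS(\xi)$ in $H^1(C,\cL'|_C)$. Multiplication by $\eta$ maps
$\Theta$ to $\cL'|_C$ with cokernel of finite support. Hence it is surjective
on $H^1$.
\end{proof}

\begin{proposition}\label{degree}
We have $LL_*[Z]^{\mathrm{vir}}=\deg LL\cdot[\C^{s-1}\times\Pol_r]$, where
$$\deg LL=h_{g;k_1,\dots,k_n;\nu}\cdot\#\Aut(k_1,\dots,k_n)
\prod_j\#\Aut(\nu^j)\prod_ik_i .$$
\end{proposition}

\begin{proof}
The class has the dimension of the target, so the coefficient can be found over
any dense open set. Let $U$ be the set where the $a_j$ and the $r$ roots of the
polynomial are pairwise distinct.

Suppose that at a point over $U$ some $\Xi$ is a curve. By
Proposition~\ref{branch}, $f(\Xi)$ is one of the $r$ roots, so it is a simple
point of the branch divisor and differs from all $a_j$. The component
$B\supset\Xi$ of its fiber then has no marked points, so $g_B\ge1$ or
$\beta_B\ge2$. As $d_B\ge\beta_B\ge1$, the contribution \eqref{ghost} is at
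least $2$, a contradiction.

Thus Proposition~\ref{trans} applies everywhere over $U$. There
$[Z]^{\mathrm{vir}}$ is the fundamental class, and a general fiber of $LL$ is
finite, reduced, and consists of smooth curves. On such a curve, $f-a_j$
vanishes on $D_j$, and the branch multiplicity at $a_j$ is exactly
$\sum_{j(l)=j}(e_l-1)$. So $f$ is one of the coverings counted by the Hurwitz
number. Conversely, such a covering gives a point of the fiber once we number
its poles, number its multiple points over the $a_j$, and choose one of the
$k_i$ possible vectors $\tau_i$ at each pole.
\end{proof}

We now compute $\deg LL$ by localization, which for Deligne--Mumford stacks is
proved in~\cite{Kr}. Let $L$ be a common multiple of the $k_i$, and let
$\zeta\in\C^*$ act by
$$f\mapsto\zeta^Lf,\qquad a\mapsto\zeta^La,\qquad
\tau_i\mapsto\zeta^{L/k_i}\tau_i .$$
Specialize the equivariant parameter so that $f$ has weight $1$. Then
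$w_i=1/k_i$. The section that defines $Z$ is an invariant section of $\HH$
twisted by weight $1$, and the Euler class of this bundle is $c(\HH)$. So the
pushforward of $[Z]^{\mathrm{vir}}$ to $\cP$ is the pullback from $N$ of
$\Omega_\nu(1/k_1,\dots,1/k_n)$.

The fixed locus of $\cP$ is $\bM_{g,n+m}$. Its normal bundle is filtered by the
tangent lines at the $p_i$, with Euler classes $1/k_i-\psi_i$, and by trivial
lines of weights $1-u/k_i$ for the coefficients $c_{i,u}$, $0<u<k_i$. Its Euler
class is therefore
$$\prod_i\frac{(k_i-1)!}{k_i^{k_i}}\,(1-k_i\psi_i).$$
Write $[Z]^{\mathrm{vir}}$ as the pushforward of a localized class on the fixed
locus of $Z$. By the above, the image of that class in $\bM_{g,n+m}$ is
\begin{equation}\label{loc}
\prod_i\frac{k_i^{k_i}}{(k_i-1)!}\cdot
\frac{\Omega_\nu(1/k_1,\dots,1/k_n)}{\prod_i(1-k_i\psi_i)} .
\end{equation}

On the other hand, $LL$ is proper and equivariant. The weights on $\C^{s-1}$
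equal $1$, and those on $\Pol_r$ are $1,2,\dots,r$. Proposition~\ref{degree}
concerns cycles of top dimension, so it holds equivariantly. Localizing it at
the origin, we find that the integral of \eqref{loc} equals $\deg LL/r!$.
Substituting the value of $\deg LL$ gives \eqref{elsv}. \qed

\section{Proofs of Theorems~\ref{poly} and~\ref{locus}, and two examples}

\begin{proof}[Proof of Theorem~\ref{poly}]
A term of $\Omega_\nu$ of degree $u$ in the $w_i$, with a coefficient of
codimension $u'$, contributes a homogeneous Laurent polynomial of degree
$3g-3+n+m-u-u'$. We have $0\le u+u'\le\operatorname{rk}\HH=g+b+m-s$, which
gives the bounds. The term with $u=u'=0$ is $1$, and the string equation gives
its contribution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{locus}]
Since $r=0$, Proposition~\ref{branch} shows that $\eta$ has no zeros. By
Proposition~\ref{trans}, $Z$ is smooth of dimension $s-1$, the smooth curves
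are dense in it, and $[Z]^{\mathrm{vir}}=[Z]$. On a smooth curve, $df$ has
divisor $\sum(e_l-1)q_l-\sum(k_i+1)p_i$. As $a_1=0$, the marked curve
determines $f$ up to a factor. So $H$ has pure dimension $s-2$, and $Z$ maps to
$\overline H$.

Hence the class \eqref{loc} is supported on $\overline H$. The coefficient of a
component of $\overline H$ is the equivariant integral of $1$ over the fiber of
$Z$ at a general point of that component. This fiber is a smooth curve, in
which the points with singular $C$ form a finite set. The function $f$ has
$a\ne0$, since a function with a single finite critical value has only one
finite critical point, while $m\ge2$. So $LL$ maps the fiber properly onto the
line spanned by $a$, with degree $\prod k_i$. The line has weight $1$, so the
integral is $\prod k_i$. Dividing \eqref{loc} by this number proves the
theorem.
\end{proof}

In both examples $s=1$ and $\nu^1=(3)$, so $V=0$ and there is one point $q$.

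\subsection*{Genus zero, two poles}
Here $N=\C^2$. If the two tails have lengths $\ell_1$ and $\ell_2$, then
$\alpha=\min(\ell_1,\ell_2)$ at the vertex of $q$. So $\tN$ is the blow-up of
the origin. Let $\Sigma$ be the exceptional divisor. Restriction to the two
fixed points gives $c(\HH)=(1-\Sigma)^2$. Hence $\Omega_\nu=1-w_1w_2$, and
$$h_{0;k_1,k_2;(3)}=\frac{(k-2)!}{\#\Aut(k_1,k_2)}\,
\frac{k_1^{k_1}k_2^{k_2}}{k_1!\,k_2!}\Bigl(1-\frac1{k_1k_2}\Bigr).$$
For $(k_1,k_2)=(1,1),(2,1),(2,2)$ this gives $0,1,3$, as does a direct count of
permutations. These Hurwitz numbers, taken for all $k_1,k_2$, determine the
polynomial $1-w_1w_2$, and it is not a product of linear factors. So no
equivariant vector bundle on $N$ itself can replace $\HH$ in
Theorem~\ref{main}.

\subsection*{Genus one, one pole}
Let $\ell$ be the length of the tail carrying $p$; its divisor has class
$w-\psi_p$. Away from the root, $\alpha=\ell$ at all vertices of $G$, with two
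exceptions. On an unmarked elliptic tail attached by an edge of length
$\ell_0$, it is $\ell-\min(\ell,\ell_0)$. On a rational bridge that carries $q$
and is attached by two nonseparating edges of lengths $\ell_1,\ell_2$, it is
$\ell+\min(\ell_1,\ell_2)$.

Put $y=1-w+\psi_p$. Without the exceptions, $c(\HH)$ would be
$(y-\lambda_1)(y+\psi_q)(y+2\psi_q)$. The first exception adds an exceptional
divisor to the factor $y-\lambda_1$, which does not change the pushforward. The
second acts as in the previous example and contributes $-y\beta$, where $\beta$
is the class of the curve with the bridge, a point of degree $\frac12$ in
$\bM_{1,2}$. The integral in \eqref{elsv} is thus
$$\frac{(k-1)(k+1)(k+2)}{24k}-\frac{k-1}{2k}=\frac{(k-1)(k-2)(k+5)}{24k},$$
in agreement with the Frobenius character formula.

\end{document}
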